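\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Convergence of the Q-tensor flow through the collision of point defects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Q-tensor flow in $\R^3$ as the parameter $\ep$ tends to zero, for axially symmetric data with finitely many point defects and with entropy below that of a harmonic sphere. First, we show that the limits obey a comparison principle for all time, including across collisions of defects. It follows that, for generic data and for all star-shaped data, the whole family converges to one harmonic map flow, which does not depend on the material constants. Second, we prove that a pair of defects collides in finite time, at a distance comparable to $\sqrt{T-t}$ and with self-similar blow-up limits. For star-shaped data the limit is smooth after the collision. The main tool is a pointwise gradient estimate of Modica type.
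\end{abstract}

\section{Introduction}

A nematic liquid crystal can be described by a unit vector field $n$, as in the Oseen--Frank and Ericksen--Leslie theories, or by a symmetric traceless tensor $Q$, as in the Landau--de Gennes theory. The two descriptions differ most at defects. A point defect is a singularity of $n$, while $Q$ stays smooth even when two defects meet and annihilate. One would therefore like the tensor theory to tell us how to continue the vector theory past its singularities.

Majumdar--Zarnescu \cite{MZ} studied the Oseen--Frank limit of minimizers. In the dynamic case, Wang--Zhang--Zhang \cite{WZZ} and Feng--Hong--Mei \cite{FHM} justified the limit as long as the limiting solution is smooth, and Xin--Zhang \cite{XZ} obtained global weak limits in two dimensions. For the flow without velocity in $\R^3$, Wang--Wang--Zhang \cite{WWZ} proved that a subsequence converges weakly, for all time, to a partially regular harmonic map flow. Their proof uses the method of Struwe and Chen--Struwe \cite{St,CS}.

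This does not identify the limit. Weak harmonic map flows are not unique \cite{Co}, even among axially symmetric maps with point singularities \cite{BDP}. Nor does it say what happens when defects collide. The interaction of two point defects was studied formally by Pismen--Rubinstein \cite{PR}. The axially symmetric class goes back to work on harmonic maps and their flow such as \cite{HLP,Gr}. The blow-up constructed in \cite{DDPW} is of a different kind: a harmonic sphere concentrates along a circle.

In this paper we identify the limit through collisions for a class of axially symmetric data, and we describe the collisions. We know of no earlier result of this kind for flows from $\R^3$ to $S^2$.

\subsection{The Q-tensor flow with axial symmetry}

Let $a,b,c>0$, and let $\tilde f_B$ be the bulk energy $-\frac a2|Q|^2-\frac b3\mathrm{tr}\,Q^3+\frac c4|Q|^4$ minus its minimum. It vanishes exactly on
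\[
\mathcal N=\Big\{s_+\big(n\otimes n-\tfrac13 Id\big):n\in S^2\Big\},\qquad s_+=\frac{b+\sqrt{b^2+24ac}}{4c}.
\]
Write $\mathcal J$ for its gradient in the space of symmetric traceless matrices. Setting the remaining constants equal to one, we consider
\begin{equation}\label{eq:Q}
\pa_tQ_\ep=\Delta Q_\ep-\ep^{-1}\mathcal J(Q_\ep),\qquad Q_\ep|_{t=0}=s_+\big(n_0\otimes n_0-\tfrac13Id\big).
\end{equation}
By \cite{WWZ}, every sequence $\ep\to0$ has a subsequence along which $Q_\ep\rightharpoonup s_+(n\otimes n-\frac13Id)$, where $n$ is a weak solution of
\[
\pa_tn=\Delta n+|\na n|^2n,\qquad n|_{t=0}=n_0 .
\]
We call any such $n$ a \emph{limit issuing from $n_0$}.

Let $(r,\varphi,z)$ be cylindrical coordinates. We call a map \emph{symmetric} if
\[
n=(\sin\psi\cos\varphi,\ \sin\psi\sin\varphi,\ \cos\psi)
\]
with an angle $\psi$ independent of $\varphi$. For such maps the harmonic map flow reads
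\begin{equation}\label{eq:psi}
\pa_t\psi=\Delta\psi-\frac{\sin\psi\cos\psi}{r^2}\qquad(r>0),
\end{equation}
where $\Delta$ is always the Laplacian of $\R^3$. At a point of the axis where $n$ is continuous, $\psi$ has a value in $\pi\mathbb Z$, its \emph{axis value}. An interval $(k\pi,(k+1)\pi)$ with $k\in\mathbb Z$ is called a \emph{band}. A \emph{hedgehog} is a time-independent map with $\psi=\pm\theta+k\pi$, where $\theta$ is the polar angle seen from a point of the axis. The basic example is $x/|x|$.

With $G_\tau(x)=(4\pi\tau)^{-3/2}e^{-|x|^2/4\tau}$, define the entropy
\[
\lambda(n_0)=\sup_{x\in\R^3,\ \tau>0}\ \tau\int_{\R^3}|\na n_0(y)|^2G_\tau(y-x)\,dy .
\]
A hedgehog has entropy $1$. A harmonic map $\R^2\to S^2$ of degree one and finite energy, regarded as a map on $\R^3$, has entropy $2$.

\begin{Definition}
A symmetric map $n_0$ is \emph{admissible} if the following hold.
\begin{enumerate}
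\item $\psi_0=0$ outside a bounded set, and $n_0$ is locally Lipschitz outside a finite subset $D$ of the axis.
\item For each $d\in D$, the maps $n_0(d+\rho\,\cdot)$ converge to a hedgehog in $C^2_{loc}(\R^3\setminus\{0\})$ as $\rho\to0$.
\item $\lambda(n_0)<2$.
\end{enumerate}
The points of $D$ are the \emph{defects} of $n_0$. We write $n_0\prec\tilde n_0$ if $\psi_0\le\tilde\psi_0$ and the two maps have no common defect. We call $n_0$ \emph{star-shaped} if $0\notin D$ and $\psi_0(\kappa x)\le\psi_0(x)$ for all $\kappa>1$.
\end{Definition}

\subsection{Main results}

\begin{Theorem}\label{thm:main}
Let all the initial data below be admissible.
\begin{enumerate}
\item If $n$ and $\tilde n$ are any limits issuing from $n_0\prec\tilde n_0$, possibly for different values of $a,b,c$, then $\psi\le\tilde\psi$ for all time.
\item Let $(n_0^\sigma)$ be a family indexed by an interval, with $n_0^\sigma\prec n_0^{\sigma'}$ for $\sigma<\sigma'$. Then for all but countably many $\sigma$, the whole family $Q_\ep$ converges as $\ep\to0$, and its limiting director does not depend on $a,b,c$. The convergence holds strongly in $L^2_{loc}((0,\infty);H^1_{loc}(\R^3))$, and locally uniformly away from the singular set of the limit.
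\item The same conclusion holds for every star-shaped $n_0$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm:ann}
Let $n$ be a limit issuing from an admissible map with exactly two defects. Then there are $T\in(0,\infty)$ and a point $x_*$ of the axis with the following properties.
\begin{enumerate}
\item For $0<t<T$ the singular set consists of two points $z_-(t)<z_+(t)$ of the axis, and at both of them every tangent flow is a hedgehog. They move continuously and tend to $x_*$, which is the only singular point at time $T$. For some $C>0$ and all $t$ near $T$,
\[
C^{-1}\sqrt{T-t}\le z_+(t)-z_-(t)\le C\sqrt{T-t}.
\]
\item Every sequence $t\uparrow T$ has a subsequence along which $n(x_*+\sqrt{T-t}\,\cdot,t)$ converges to a weak solution $N$ of
\[
\Delta N-\tfrac12x\cdot\na N+|\na N|^2N=0
\]
with exactly two singular points. The convergence is smooth away from these points.
\item Let $\eta$ be a smooth tangent field along $N$, compactly supported away from the singular points. If its components in the frame $(\pa_\psi N,e_\varphi)$ have zero mean in $\varphi$, then
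\[
\int_{\R^3}\big(|\na\eta|^2-|\na N|^2|\eta|^2\big)G_1\,dx\ge0 .
\]
\item If $n_0$ is star-shaped, then $n$ is smooth for all $t>T$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
Section \ref{sec:ex} gives star-shaped admissible data with two defects, and admissible data with any even number of defects. It also shows that every admissible map lies in a family as in Theorem \ref{thm:main}(2) that is continuous in $H^1$. So the data for which the whole family converges are dense among admissible data.

The proofs apply without change to the Ginzburg--Landau approximation $\pa_tv=\Delta v+\ep^{-1}(1-|v|^2)v$. It therefore selects the same solution, for star-shaped data and for all but countably many $\sigma$.
\end{Remark}

\begin{Remark}
We do not treat data without symmetry, or data with $\lambda(n_0)\ge2$, for which harmonic spheres may bubble off. We also do not prove that the profile $N$ is unique. Part 3 of Theorem \ref{thm:ann} is a linear statement.
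\end{Remark}

The obstacle to comparison is that \eqref{eq:psi} says nothing about where the axis value jumps. One has to show that the defects of two ordered limits never touch. Our starting point is that
\begin{equation}\label{eq:Y}
Y=r^2|\na\psi|^2-\sin^2\psi
\end{equation}
obeys a maximum principle, so that $Y\le0$ on every blow-up limit. This is an analogue of Modica's estimate \cite{Mo} and of its parabolic form in \cite{Il}. At a collision, $Y\not\equiv0$ produces an instability that separates ordered solutions. At a single defect there is no such instability, and we use a barrier together with a decay estimate for $Y$.

The use of positive Jacobi fields at a common singular point follows Simon \cite{Si}; see \cite{CCMS} for mean curvature flow. The passage from comparison to uniqueness for generic or star-shaped data is modelled on the level set flow \cite{ES,So}.

\section{Technical lemmas and compactness}

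Fix $\Lambda<2$. For $X=(x,t)$ let $P_\rho(X)=B_\rho(x)\times(t-\rho^2,t+\rho^2)$. The \emph{rescaling} of a map $n$ at $X$ with scale $\rho$ is $n(x+\rho\,\cdot,t+\rho^2\cdot)$. All solutions of the equation in \eqref{eq:Q} considered below satisfy $|Q|\le\sqrt{2/3}\,s_+$, as in \cite[Lemma 2.6]{WWZ}. Set
\begin{gather*}
e=s_+^{-2}\big(\tfrac12|\na Q|^2+\ep^{-1}\tilde f_B(Q)\big),\\
\Phi(X,\tau)=\tau\int e(y,t-\tau)G_\tau(y-x)\,dy,\qquad
\Psi(X,\tau)=\frac1{\log4}\int_\tau^{4\tau}\Phi(X,\tau')\frac{d\tau'}{\tau'}.
\end{gather*}
For an $\mathcal N$-valued map, $e=|\na n|^2$. If $\pa$ is any of $\pa_t,\pa_1,\pa_2,\pa_3$, then
\begin{equation}\label{eq:cons}
s_+^2\,\pa e=\dv(\na Q:\pa Q)-\pa_tQ:\pa Q .
\end{equation}
We use three known facts.

\medskip\noindent
(F1) \emph{Monotonicity} \cite[Lemma 2.7]{WWZ}. For a constant $c_0>0$,
\[
\pa_\tau\Phi(X,\tau)\ge\frac{c_0}{\tau}\int\big|(y-x)\cdot\na Q-2\tau\pa_tQ\big|^2(y,t-\tau)\,G_\tau(y-x)\,dy .
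\]
In particular, the solution of \eqref{eq:Q} satisfies $\Phi\le\lambda(n_0)$.

\medskip\noindent
(F2) \emph{Local bounds.} If $\Phi\le\Lambda$, then $\int_{B_\rho(x)}e\le C\rho$ at each time. By \eqref{eq:cons}, the local energy also controls $\pa_tQ$ in $L^2_{loc}$, up to the initial time.

\medskip\noindent
(F3) \emph{Small energy regularity} \cite{CS}, \cite[Lemmas 2.9 and 2.10]{WWZ}. There are $\ep_0,\delta_0,C>0$ such that, if $\Phi\le\Lambda$ everywhere and $\Psi(X,\tau)\le\ep_0$, then $e\le C/\tau$ in $P_{\delta_0\sqrt\tau}(X)$.

\medskip
The constants in (F3) depend neither on $\ep$ nor on $\tau$. Indeed, the bound $\Phi\le\Lambda$ replaces the total energy in the estimate of the Gaussian tails. Moreover, the Bochner inequality
\begin{equation}\label{eq:boch}
(\pa_t-\Delta)e+C^{-1}\big(|\na^2Q|^2+\ep^{-2}|\mathcal J(Q)|^2\big)\le Ce^2,
\end{equation}
which is usually stated near $\mathcal N$, also holds away from $\mathcal N$, because $\ep^{-1}\le Ce$ there.

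\begin{Definition}
A map $n\in H^1_{loc}(\R^3\times(t_*,\infty);S^2)$ is a \emph{limit flow} if $s_+(n\otimes n-\frac13Id)$ is the $L^2_{loc}$ limit of solutions $Q_j$ with $\ep_j\to0$ and $\Phi_j\le\Lambda$, defined on time intervals that exhaust $(t_*,\infty)$. It is \emph{eternal} if $t_*=-\infty$.
\end{Definition}

The next lemma follows the blow-up analysis of Lin and Lin--Wang \cite{Li,LW}. We give the proof because the potential is different.

\begin{Lemma}\label{lem:strong}
In this definition, $\na Q_j$ converges strongly in $L^2_{loc}$ and $\ep_j^{-1}\tilde f_B(Q_j)\to0$ in $L^1_{loc}$.
\end{Lemma}

\begin{proof}
Pass to a subsequence with $e_j\,dxdt\rightharpoonup\mu$ and $|\pa_tQ_j|^2dxdt\rightharpoonup\mu'$. Let $\Sigma$ be the closed set where $\Psi_\mu(X,\tau)\ge\ep_0$ for all small $\tau$. By (F3) and \eqref{eq:boch}, we have $\mu=|\na n|^2dxdt$ outside $\Sigma$. Since $\mu(P_\rho)\le C\rho^3$, it suffices to show that the parabolic Hausdorff measure $\mathcal P^3(\Sigma)$ is zero.

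Suppose it is not. Then some $X\in\Sigma$ satisfies
\[
\rho^{-1}\mu'(P_\rho(X))\to0,\qquad\limsup_{\rho\to0}\rho^{-3}\mathcal P^3_\infty(\Sigma\cap P_\rho(X))>0 .
\]
Rescale at $X$ and take a diagonal sequence, keeping the same notation. Now $\pa_tQ_j\to0$ in $L^2_{loc}$, the function $\Psi_\mu(0,\cdot)$ is constant, and still $\mathcal P^3(\Sigma)>0$. By \eqref{eq:cons}, $\mu$ does not depend on $t$. So $\Sigma$ contains a point $(y,-1)$ with $y\ne0$. By (F1), $x\cdot\na Q_j\to0$ in $L^2$ near that point. Rescaling there and rotating the coordinates, we may assume that
\[
g_j=|\pa_tQ_j|^2+|\pa_3Q_j|^2\to0\ \text{ in }L^1_{loc},\qquad 0\in\Sigma .
\]
By \eqref{eq:cons} and (F2), $\mu$ is the product of a finite measure in $x'=(x_1,x_2)$ with $dx_3\,dt$. Hence $\Sigma=\Sigma'\times\R^2$ with $\Sigma'$ finite.

Take a closed disc $B'$ whose interior contains $\Sigma'$. The maximal theorem gives a bounded sequence $(z_j,t_j)$ such that
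\[
\sup_{\rho\le1}\ \rho^{-3}\int_{|x_3-z_j|<\rho,\ |t-t_j|<\rho^2}\int_{B'}g_j\to0 .
\]
Choose $\tau_j$ with $\max_{x'\in B'}\Psi_j((x',z_j,t_j),\tau_j)=\ep_0/2$. Then $\tau_j\to0$, and the maximum points approach $\Sigma'$. Rescale at these points with scale $\sqrt{\tau_j}$. Again $g_j\to0$, so the limit measure does not depend on $(x_3,t)$. It satisfies $\Psi(\cdot,1)\le\ep_0/2$ everywhere, with equality at the origin.

By (F3), the limit is a smooth nonconstant map $Q(x')$ with $\int_{\R^2}e\le4\pi\Lambda<8\pi$. It is a steady solution with a parameter $\ep'\in[0,\infty]$. If $\ep'>0$, the Pohozaev identity shows that the potential term vanishes. Then $Q$ is bounded and harmonic, hence constant. If $\ep'=0$, then $Q$ lifts to a nonconstant harmonic map $\R^2\to S^2$, whose energy is at least $8\pi$. Both cases are impossible.
\end{proof}

It follows that limit flows satisfy (F1)--(F3) with $e=|\na n|^2$. They also satisfy the stationarity identity
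\begin{equation}\label{eq:stat}
\iint|\na n|^2\dv\xi-2\,\pa_in\cdot\pa_jn\,\pa_i\xi_j=2\iint\pa_tn\cdot(\xi\cdot\na n).
\end{equation}
The density $\Theta(X)=\lim_{\tau\to0}\Psi(X,\tau)$ is upper semicontinuous. Either $\Theta(X)=0$ and $n$ is smooth near $X$, or $\Theta(X)\ge\ep_0$. We call $X$ regular or singular accordingly.

A diagonal argument and Lemma \ref{lem:strong} show that \emph{limit flows form a compact class}. The gradients converge in $L^2_{loc}$, the functions $\Psi$ converge, and the convergence is smooth near regular points of the limit.

In particular, the rescalings at a fixed point subconverge, as the scale tends to zero, to eternal limit flows called \emph{tangent flows}. By (F1), a tangent flow has the form $N(x/\sqrt{-t})$ for $t<0$. We call $N$ its \emph{profile}.

\begin{Lemma}\label{lem:tangent}
Let $n$ be a tangent flow.
\begin{enumerate}
\item If its profile is invariant under translations in one direction, then it is constant.
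\item Every point $(x,0)$ with $x\ne0$ is regular.
\item The profile has finitely many singular points. At each singular point with $t<0$ we have $\Theta=1$, and the tangent flows there are of the form $Rx/|x|$ with $R\in O(3)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $x'$ be the component of $x$ orthogonal to that direction. At $t=-1$ we have $\pa_tn=\frac12x\cdot\na N$. Taking $\xi=G_1x'$ in \eqref{eq:stat} gives $\int|x'|^2|\na N|^2G_1=0$.

(2) The profile of a tangent flow at $(x,0)$ is invariant in the direction $x$, so (1) applies.

(3) Near such a point $|\pa_tn|\le C|\na n|$. So its tangent flows do not depend on time and are homogeneous of degree zero. By (2), they restrict to smooth harmonic maps $S^2\to S^2$. The density equals the absolute value of the degree, which is therefore $1$. By \eqref{eq:stat}, the energy density on $S^2$ has its centre of mass at the origin. A conformal diffeomorphism with this property is an isometry \cite{BCL}. Thus the singular points of $N$ are isolated, and by (2) they form a bounded set.
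\end{proof}

\section{A gradient estimate and the structure of the singular set}

A limit issuing from admissible data is a limit flow with $\Lambda=\lambda(n_0)$. It is also symmetric. Indeed, uniqueness for \eqref{eq:Q} gives $Q_\ep(Rx,t)=RQ_\ep(x,t)R^T$ for all $R\in O(3)$ fixing $e_3$. An $H^1$ lifting is unique up to a global sign \cite{BC}, and the initial datum fixes that sign. Hence $n(Rx,t)=Rn(x,t)$.

From now on all flows are symmetric. A tangent flow at a point off the axis is translation invariant. By Lemma \ref{lem:tangent}(1), all singular points therefore lie on the axis, and $\psi$ is a smooth solution of \eqref{eq:psi}.

Near a regular point of the axis, $\psi-k\pi$ is $r$ times a smooth function that is even in $r$. The operator $\Delta+\frac2r\pa_r$ is the Laplacian of $\R^5$ acting on such functions. We use this whenever we apply the strong maximum principle on the axis.

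Set $\ell=r/|\sin\psi|$. For a hedgehog, $\ell$ is the distance to its centre. When $\psi$ lies in a band, we subtract a multiple of $\pi$ so that $0<\psi<\pi$, and put $u=\log\tan(\psi/2)$. Then \eqref{eq:psi} becomes
\begin{equation}\label{eq:u}
\pa_tu=\Delta u-w\tanh u,\qquad w:=|\na u|^2-\frac1{r^2}=\frac{Y}{r^2\sin^2\psi}.
\end{equation}

\begin{Lemma}\label{lem:Y}
Let $\psi$ solve \eqref{eq:psi}. Put $p=|\na\psi|$, $\nu=\na\psi/p$ and $F=\sin\psi\cos\psi$. Wherever $p>0$,
\[
(\pa_t-\mathcal A)Y\le0,\qquad\mathcal A=\Delta-\frac2r\Big(\frac F{rp}+\nu_r\Big)\nu\cdot\na .
\]
\end{Lemma}

\begin{proof}
Differentiating \eqref{eq:psi} gives
\[
(\pa_t-\Delta)Y=-2r^2|\na^2\psi|^2+\frac{4Fp\nu_r}r-4p^2-8rp\,\pa_rp+\frac{2F^2}{r^2}.
\]
Let $\nu'$ be a unit vector orthogonal to $\nu$ in the $(r,z)$ plane, and let $\xi=\na Y/(2rp)$. Then
\[
|\na^2\psi|^2\ge|\na p|^2+(\nu'\cdot\na p)^2+\frac{p^2\nu_r^2}{r^2},\qquad r\na p=\frac Fr\nu-pe_r+\xi .
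\]
Insert the second relation and use $\nu_r^2+\nu_r'^2=1$. The terms without $\xi$ cancel. The terms linear in $\xi$ add up to $-4(F/r+p\nu_r)\,\nu\cdot\xi$. The quadratic terms are nonpositive.
\end{proof}

\begin{Lemma}\label{lem:modica}
Every eternal limit flow satisfies $Y\le0$. If it is not constant, then $\psi$ lies in a single band, and $\ell$ is smooth and positive on the regular set. On the regular part of the axis,
\begin{equation}\label{eq:axis}
\pa_t\ell-\pa_z^2\ell=-2w\ell\ge0 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $M$ be the supremum of $Y$ over all points and all eternal limit flows. By scaling and translation, it is enough to look at $(r,z,t)=(1,0,0)$. So $M$ is finite and attained, by compactness. If $M>0$, Lemma \ref{lem:Y} and the strong maximum principle give a flow with $Y=M$ for all $r>0$ and $t\le0$. Then $|\na n|^2\ge M/r^2$, which is not locally integrable. Hence $Y\le0$.

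By Gronwall's inequality, at each time $\sin\psi$ vanishes either everywhere or nowhere in $\{r>0\}$. The function $A=\sin\psi/r$ solves
\[
\pa_tA=\Delta A+\tfrac2r\pa_rA+|\na n|^2A .
\]
By the strong maximum principle, once it has no zeros in $\{r>0\}$ it never acquires any. So if it vanishes at one time, it vanishes at all earlier times, and $n$ is constant by (F1). Otherwise $\psi$ lies in one band, and $A\ne0$ at regular points of the axis as well.

To prove \eqref{eq:axis}, we may assume that the axis value is $0$, after replacing $\psi$ by $\pi-\psi$ if necessary. Write $u=\log r+v$. On the axis we have $\tanh u=-1$, $w=2v_{rr}+v_z^2$ and $\ell=\frac12e^{-v}$. So \eqref{eq:u} gives $v_t=v_{zz}-v_z^2+2w$, which is \eqref{eq:axis}.
\end{proof}

Rescaling with scale $r$, we deduce that every limit flow satisfies
\begin{equation}\label{eq:limsupY}
\limsup_{r\to0}Y\le0,\qquad\text{locally uniformly in }(z,t).
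\end{equation}

\begin{Lemma}\label{lem:dich}
At a singular point $X$, exactly one of the following holds.
\begin{enumerate}
\item $\Theta(X)=1$, and every profile at $X$ is a hedgehog.
\item $\Theta(X)>1$, and every profile at $X$ has at least two singular points and satisfies $Y\not\equiv0$.
\end{enumerate}
Moreover, if $\Psi\le1$ at all points and scales, then the flow is a hedgehog before the time of $X$. If it is also eternal, it is a hedgehog for all time.
\end{Lemma}

\begin{proof}
Consider a tangent flow at $X$. On the regular part of the axis at $t=-1$, put $W=e^{-z^2/4}(z\ell'-\ell)$. By \eqref{eq:axis} and self-similarity,
\[
W'=ze^{-z^2/4}\big(\ell''-\tfrac z2\ell'+\tfrac12\ell\big)=2zw\ell\,e^{-z^2/4}.
\]
Lemma \ref{lem:tangent}(2) shows that $\ell'$ is bounded at infinity, so $W(\pm\infty)=0$. If there were no singular point with $z\ge0$, then $W$ would be nonincreasing on $[0,\infty)$ with $W(0)<0$. This is impossible. The same holds for $z\le0$. So the profile has singular points, and the extreme ones satisfy $z_-\le0\le z_+$.

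If $Y\equiv0$, then $W=0$ on $(z_+,\infty)$, so $\ell$ is a positive multiple of $z$ there. Since $\ell\to0$ at $z_+$ by Lemma \ref{lem:tangent}(3), we get $z_+=0$. Likewise $z_-=0$.

Suppose that $z_-=z_+=0$. Let $u_H$ correspond to the hedgehog centred at the origin with the same band and axis values. The function $g=u-u_H$ is smooth and scale invariant on $\{x\ne0,\ t\le0\}$, and it tends to zero as $|x|^2/|t|\to0$. It solves
\[
\pa_tg=\Delta g-\tanh u\,\na(u+u_H)\cdot\na g .
\]
A nonzero extremum would be attained, which contradicts the strong maximum principle. So the profile is a hedgehog, and $\Theta(X)=1$.

Suppose that $z_-<z_+$, and let $Z$ be a singular point of the tangent flow at time $-1$. Then $\Psi(Z,\tau)$ increases from $1$ to $\Theta(X)$. If it were constant, the flow would coincide for $t<-1$ with its own tangent flow at $Z$, which has only one singular point at each time. So $\Theta(X)>1$.

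Finally, let $\Psi\le1$. Then $\Psi(X,\cdot)\equiv1$. Before the time of $X$, the flow therefore coincides with its tangent flow at $X$, which is a hedgehog. If the flow is eternal, (F1) and (F3) show that it is regular for large $|x|$ on each bounded time interval. Thus its axis values at $z=+\infty$ and $z=-\infty$ always differ. So there is a singular point at every later time, and the argument applies to it too.
\end{proof}

We record a consequence that will be used several times.

\medskip\noindent
(S) \emph{Arbitrarily close to a singular point, and at one common earlier time, there are two regular points of the axis whose axis values differ by $\pi$.}

\medskip\noindent
In particular, if $n_j\to n$, then every singular point of $n$ is a limit of singular points of $n_j$.

\begin{Lemma}\label{lem:band}
Near a singular point $X$, the angle $\psi$ lies in a single band, and $\ell\to0$ at $X$.
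\end{Lemma}

\begin{proof}
Let $Z_j\to X$ be regular points, at parabolic distance $\rho_j$ from the singular set. Rescale at a nearest singular point with scale $\rho_j$. A subsequence converges to an eternal flow that is singular at the origin. By (S), the rescaled points $Z_j$ converge to a regular point of it. Lemma \ref{lem:modica} now shows that $\ell(Z_j)/\rho_j$ is bounded. In particular, $\sin\psi\ne0$ on the part $\{r>0\}$ of a small cylinder about $X$, and this part is connected.
\end{proof}

\begin{Lemma}\label{lem:hedge}
Let limit flows $n_j$ converge to a hedgehog $H$ centred at the origin. Fix a ball $B_R$ and a compact time interval $I$. For large $j$, the flow $n_j$ has exactly one singular point in $B_R$ at each time in $I$, and its density is $1$. Any sequence of rescalings of $n_j$ at these points, with scales tending to zero, converges to $H$.
\end{Lemma}

\begin{proof}
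Singular points exist because the axis values on the two sides of the origin differ, and they converge to the centre of $H$. By (F1), any limit of rescalings as in the statement has $\Psi\le1$. By Lemma \ref{lem:dich} it is a hedgehog. The angles of hedgehogs centred at the origin form a discrete set, and rescalings depend continuously on the scale. So the limit is $H$.

If there were two singular points at the same time, rescaling by their distance would give a limit with two singular points. So there is only one. This holds on a slightly larger time interval as well, which excludes case 2 of Lemma \ref{lem:dich}.
\end{proof}

In particular, near a point of density $1$ the singular set is a continuous curve of such points, parametrized by time.

Lemma \ref{lem:hedge} also gives convergence that is uniform over all scales. Given regular points of $n_j$ in $B_R\times I$, rescale at the singular point of the same time, with scale equal to the distance between the two. The rescaled flows converge smoothly to $H$ near the unit sphere. For example, the ratio of $\ell_j$ to the distance from the singular point tends uniformly to $1$.

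\begin{Lemma}\label{lem:initial}
Let $n$ issue from admissible data. Its singular set is bounded. The angle can be normalized so that $\psi\to0$ as $|x|\to\infty$, uniformly on bounded time intervals. As $t\to0$, the following hold.
\begin{enumerate}
\item The set $\{\dist(x,D)\ge\sqrt t\}$ is regular, and $\psi-\psi_0\to0$ uniformly on it. Outside any fixed neighbourhood of $D$, $\sqrt t\,|\na n|\to0$ uniformly.
\item For $d\in D$, the ball $B_{\sqrt t}(d)$ contains exactly one singular point, of density $1$. In this ball $\ell\le2\sqrt t$, and $\psi$ lies in the band of the initial hedgehog.
\end{enumerate}
\end{Lemma}

\begin{proof}
By (F1),
\begin{equation}\label{eq:init}
\Psi((x,t),\tau)\le t\int|\na n_0(y)|^2G_t(y-x)\,dy .
\end{equation}
The right side is small when $|x|+t$ is large, so the singular set is bounded.

Take $t_j\to0$ and any points $x_j$, and rescale at $(x_j,0)$ with scale $\sqrt{t_j}$. Suppose first that $\dist(x_j,D)/\sqrt{t_j}\to\infty$. Then the data subconverge to a constant, locally uniformly and in $H^1_{loc}$. By \eqref{eq:init}, (F2) and (F3), the flows converge to the same constant, smoothly for positive times. The same argument, with translations in place of rescalings, gives the behaviour at infinity.

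In the remaining case we may rescale at $(d,0)$ with $d\in D$. The data converge to a hedgehog $H$, so the limit flow has $\Psi\le1$ by \eqref{eq:init}. By the first case, its axis values at $z=\pm\infty$ are those of $H$. So it is singular at every time. By Lemma \ref{lem:dich} it is a hedgehog, and by (F2) it equals $H$. Both assertions now follow from Lemma \ref{lem:hedge}.
\end{proof}

\section{A strong maximum principle at singular points}

We begin with an elementary observation. Let $\phi=\psi_1-\psi_2$ be the difference of a subsolution and a supersolution of \eqref{eq:psi}, in a subdomain of $\{r>0\}$ over a bounded time interval.

\medskip\noindent
(M) \emph{Suppose that $\phi_+$ tends to zero on the parabolic boundary, including the axis and infinity. Suppose also that, for some $r_0>0$, at each point of $\{\phi>0,\ r<r_0\}$ the two angles are within $\pi/4$ of the same multiple of $\pi$. Then $\phi\le0$.}

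\medskip\noindent
Indeed, $\pa_t\phi\le\Delta\phi+r_0^{-2}\phi$ on $\{\phi>0\}$.

In the next proposition the two flows may come from different potentials.

\begin{Proposition}\label{prop:strong}
Let $n,\tilde n$ be limit flows, and let $X_0=(x_0,t_0)$. Suppose that $\psi<\tilde\psi$ in the part $\{r>0,\ t<t_0\}$ of a neighbourhood of $X_0$. Then $X_0$ is not a singular point of both flows with the same band.
\end{Proposition}

\begin{proof}
Suppose it is. We may take $X_0=0$ and the band $(0,\pi)$.

\medskip\noindent
\emph{Step 1. The two densities are not both equal to $1$.}

Assume they are. Ordered hedgehogs with the same centre and band coincide, so both flows have the same tangent flow $H$. Rescale both with a small scale, and work in the part $\{\ell\le1\}$ of $B_2\times[-10,0]$. Here $\ell$, $u$, $Y$ and $\mathcal A$ refer to $n$. We write $o(1)$ for quantities that tend to zero uniformly with the scale.

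For the hedgehog $\psi=\theta$ we have $\ell=|x|$ and $\mathcal A=\Delta-4|x|^{-2}\cot\theta\,\pa_\theta$. The uniform convergence noted after Lemma \ref{lem:hedge} therefore gives, for $\gamma=\pm\frac12$,
\begin{gather}
Y=o(1)\sin^2\psi,\qquad|\na\ell|=1+o(1),\qquad\na u\cdot\na\ell=o(1)\,\ell^{-1},\label{eq:h1}\\
(\pa_t-\Delta)\ell^\gamma=-\big(\gamma^2+\gamma+o(1)\big)\ell^{\gamma-2},\label{eq:h2}\\
(\pa_t-\mathcal A)(\ell^\gamma\sin^2\psi)=\big((2-\gamma^2-\gamma)\sin^2\psi+4\cos^2\psi+o(1)\big)\ell^{\gamma-2}\ge\ell^{\gamma-2}.\label{eq:h3}
\end{gather}
These estimates are uniform up to the axis, because $\ell$ is smooth and even in $r$, and $\ell^\gamma\sin^2\psi=r^2\ell^{\gamma-2}$.

We first improve the bound on $Y$. Let $\delta=o(1)$ be such that $Y\le\delta\sin^2\psi$, and consider
\[
\overline Y=\delta\big(\ell^{1/2}+(-9-t)_+\,\ell^{-1/2}\big)\sin^2\psi .
\]
By \eqref{eq:h3}, $(\pa_t-\mathcal A)\overline Y\ge0$. Also $\overline Y\ge Y$ where $\ell=1$ or $t=-10$. Lemma \ref{lem:Y} and \eqref{eq:limsupY} give $Y\le\overline Y$. Hence
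\begin{equation}\label{eq:decay}
w\sin^2\psi=Y/r^2\le\delta\,\ell^{-3/2}\qquad\text{for }-9\le t\le0 .
\end{equation}

Next, for $\iota>0$ set
\[
\omega(t)=\iota+\tfrac14(-1-t)_+,\qquad h=1+\ell^{1/2}-\omega\,\ell^{-1/2},\qquad K=\ell^{-3/2}+\omega\,\ell^{-5/2}.
\]
Let $\Omega=\{\ell<1,\ h>0,\ -9\le t\le0\}$. Its closure contains no singular point of $n$ and no point with $t=-9$. In $\Omega$ we have $h\le2$ and $\ell^2K\le3$. So \eqref{eq:h1} and \eqref{eq:h2} give
\[
(\pa_t-\Delta)h\le-\tfrac15K,\qquad|\na u\cdot\na h|=o(1)K,\qquad|\na h|^2\le3K .
\]
Let $\underline u=u+\kappa h$ with $0<\kappa\le1$. Then $0\le\tanh\underline u-\tanh u\le C\kappa\sin^2\psi$ in $\Omega$. Using \eqref{eq:u} and \eqref{eq:decay}, we obtain
\[
(\pa_t-\Delta)\underline u+\big(|\na\underline u|^2-r^{-2}\big)\tanh\underline u\le\kappa K\big(-\tfrac15+C\delta+o(1)+3\kappa\big).
\]
Fix the scale so small that the right side is negative for all small $\kappa$. Then $\underline\psi=2\arctan e^{\underline u}$ is a subsolution of \eqref{eq:psi} in $\Omega$.

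Near $\{\ell=1\}$ both flows are regular and have the same axis values. There $(\tilde\psi-\psi)/r$ solves a heat equation in $\R^5$ with bounded potential, so it is positive up to the axis. Hence $\underline\psi\le\tilde\psi$ on $\{\ell=1\}$ for some $\kappa>0$ that does not depend on $\iota$. On $\{h=0\}$ we have $\underline\psi=\psi\le\tilde\psi$.

Where $\underline\psi>\tilde\psi$, the angle $\tilde\psi$ lies between $\psi$ and $\underline\psi\le\psi+C\kappa\sin\psi$. So the conditions of (M) at the axis hold, and $\underline\psi\le\tilde\psi$ in $\Omega$. Letting $\iota\to0$ gives
\[
\tilde u\ge u+\kappa\qquad\text{in }\{\ell<1,\ -1\le t\le0\}.
\]
This is impossible, since the two flows have the same tangent flow at the origin.

\medskip\noindent
\emph{Step 2. Tangent flows of $n$ and $\tilde n$ taken along the same scales agree for $t<0$.}

In this step $\psi\le\tilde\psi$ denote the angles of the two tangent flows. If they differ, then $\psi<\tilde\psi$ for $r>0$ and $t\le0$, by self-similarity and the strong maximum principle. By Lemma \ref{lem:tangent}(3) and Step 1, they have no common singular point with $t<0$.

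The function $g=\tilde u-u$ extends continuously to $\{t\le0\}\setminus\{0\}$, with values in $(0,\infty]$. This is clear at axis points that are regular for both flows. At a singular point of the lower flow, (S) shows that the upper flow has axis value $\pi$. Thus $\tilde u\ge-\log r-C$ nearby, while $u\le\log(2\ell/r)$. So $g\to\infty$ by Lemma \ref{lem:band}. Singular points of the upper flow are treated in the same way.

Being scale invariant, $g$ attains its minimum. By \eqref{eq:u} and Lemma \ref{lem:modica},
\[
(\pa_t-\Delta)g+\tanh\tilde u\,\na(u+\tilde u)\cdot\na g=-(\tanh\tilde u-\tanh u)\,w\ge0 .
\]
So $g$ is constant. This is a contradiction, because the profiles have singular points and $g\to\infty$ there.

\medskip\noindent
\emph{Step 3. Conclusion.}

By Steps 1 and 2, the two densities are equal and larger than $1$, and
\[
m(\rho):=(\tilde\psi-\psi)(\rho e_1,-\rho^2)\to0\qquad\text{as }\rho\to0 .
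\]
Since $m>0$, we can choose $\rho_j\to0$ with $m(\rho_j)\le m(\rho)$ for $\rho_j\le\rho\le\rho_1$. Rescale $\tilde\psi-\psi$ with scale $\rho_j$ and divide by $m(\rho_j)$. By the parabolic Harnack inequality, a subsequence converges in $\{r>0,\ t<-1\}$. The limit is a nonnegative solution of \eqref{eq:psi} linearized at a tangent flow. Let $\psi_*$ be the angle of the profile. In the variables $y=x/\sqrt{-t}$ and $s=-\log(-t)$, the limit $\phi$ satisfies
\begin{equation}\label{eq:lin}
\pa_s\phi=L\phi,\qquad L=\Delta-\frac y2\cdot\na-\frac{\cos2\psi_*}{r^2},\qquad\phi(e_1,s)\ge1\quad\text{for all }s<0 .
\end{equation}

A direct computation gives $L\sin\psi_*=-r^{-2}Y_*\sin\psi_*$. So for $\chi\in C_c^\infty(\{r>0\})$,
\[
-\int\chi\sin\psi_*\,L(\chi\sin\psi_*)\,G_1=\int\sin^2\psi_*\Big(|\na\chi|^2+\frac{\chi^2Y_*}{r^2}\Big)G_1 .
\]
The function $r^{-2}\sin^2\psi_*\,G_1$ is integrable, so standard cutoffs at the axis and at infinity make the first term as small as we like. By Lemmas \ref{lem:modica} and \ref{lem:dich}, $Y_*\le0$ and $Y_*\not\equiv0$. Hence the right side is negative for some $\chi$.

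It follows that, on a smooth bounded domain with closure in $\{r>0\}$, there is a positive Dirichlet eigenfunction $\zeta$ with $L\zeta=\mu\zeta$ and $\mu>0$. The integral $I(s)=\int\phi\,\zeta\,G_1$ satisfies $I'\ge\mu I$. So $I(s)\to0$ as $s\to-\infty$. But Harnack's inequality gives $\phi(e_1,s-1)\le CI(s)$, which contradicts \eqref{eq:lin}.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:main}: comparison}

If $\psi_0\equiv\tilde\psi_0$, then there are no defects. By Lemma \ref{lem:initial} and (S), neither flow has a first singular time. So both are smooth, and (M) applies. From now on let $\psi_0\not\equiv\tilde\psi_0$.

We first show that $\psi\le\tilde\psi$ for a short time. Let $d$ be a defect of $n_0$, with band $(k\pi,(k+1)\pi)$. Then $\tilde n_0$ is Lipschitz near $d$, with axis value at least $(k+1)\pi$. For small $t$, Lemma \ref{lem:initial} gives, in $B_{\sqrt t}(d)$,
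\[
\psi\le(k+1)\pi-\frac r{2\sqrt t}\le(k+1)\pi-o(1)\frac r{\sqrt t}\le\tilde\psi .
\]
The defects of $\tilde n_0$ are treated in the same way.

Outside these balls, both angles are uniformly close to their initial values and keep their initial axis values. Since there is no common defect, at each point with $r$ small at least one of $\psi_0,\tilde\psi_0$ is close to a multiple of $\pi$. At such a point, if $\psi>\tilde\psi$, then both angles are close to that multiple. So (M) applies.

Now suppose that $\psi\le\tilde\psi$ up to a time $t_0>0$. By the strong maximum principle, the inequality is strict for $r>0$ and $0<t\le t_0$. We claim that $\psi\le\tilde\psi$ in a full neighbourhood of each point $X$ at time $t_0$ that is singular for at least one flow.

If $X$ is singular for both, the two bands differ by Proposition \ref{prop:strong}, and the claim follows from Lemma \ref{lem:band}. Suppose that $X$ is singular only for $n$, with band $(k\pi,(k+1)\pi)$. By (S), the axis value of $\tilde n$ at $X$ is at least $(k+1)\pi$. Since $\ell\to0$ at $X$,
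\[
\psi\le(k+1)\pi-r/\ell\le(k+1)\pi-Cr\le\tilde\psi
\]
near $X$. The remaining case is symmetric, and the claim is proved.

The other points of the axis at time $t_0$ are regular for both flows, with ordered axis values. By compactness and the decay at infinity, (M) applies on some interval $[t_0,t_0+\delta]$. So the ordering holds for all time. \qed

\subsection{Proof of Theorem \ref{thm:main}: convergence}

By Lemma \ref{lem:strong} and (F3), it suffices to show that all limits issuing from the given datum coincide.

For part 2, let $B$ be a closed rational box in $\{(r,z,t):r>0,\ t>0\}$. Let $\underline I_B(\sigma)$ and $\overline I_B(\sigma)$ be the infimum and supremum of $\int_B\psi$ over all limits issuing from $n_0^\sigma$, for all $a,b,c$. By part 1,
\[
\overline I_B(\sigma)\le\underline I_B(\sigma')\qquad\text{for }\sigma<\sigma' .
\]
So the open intervals $(\underline I_B(\sigma),\overline I_B(\sigma))$ are disjoint, and only countably many of them are nonempty. Outside a countable set of $\sigma$ they are empty for every $B$, and then the limit is unique.

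For part 3, let $n$ and $\tilde n$ both issue from a star-shaped $n_0$. The flow $n(\kappa x,\kappa^2t)$ is a limit issuing from $n_0(\kappa\,\cdot)$. For $\kappa>1$ close to $1$ we have $n_0(\kappa\,\cdot)\prec n_0$. Hence $\psi(\kappa x,\kappa^2t)\le\tilde\psi(x,t)$. Let $\kappa\to1$ and exchange the two flows. \qed

\subsection{Proof of Theorem \ref{thm:ann}}

\emph{Parts 1 and 2.} By Lemmas \ref{lem:hedge} and \ref{lem:initial}, the set $\{\Theta>1\}$ is a compact subset of $\{t>0\}$. Before its first time, the singular set consists of exactly two continuous curves of density $1$. These curves cannot continue forever, since the singular set is bounded. So there is an earliest point $(x_*,T)$ with $\Theta>1$.

Given $t_j\uparrow T$, rescale at this point with scale $\sqrt{T-t_j}$ and pass to a tangent flow. By Lemma \ref{lem:dich}, its profile $N$ has at least two singular points. The axis value jumps at each of them, so each is a limit of rescaled singular points of $n(\cdot,t_j)$. There are therefore exactly two, and they are the limits of the rescaled points $z_\pm(t_j)$. Since the sequence was arbitrary, the two-sided bound follows. By (S), there is no other singular point at time $T$.

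\medskip\noindent
\emph{Part 3.} We use the Fourier decomposition familiar from Ginzburg--Landau vortices \cite{Mi}. The axis has zero capacity, so we may assume that $\eta$ vanishes near it. For $\eta=\alpha\,\pa_\psi N+\beta e_\varphi$, the integrand is $G_1$ times
\[
|\na_{r,z}\alpha|^2+|\na_{r,z}\beta|^2+\frac{(\alpha_\varphi-\beta\cos\psi)^2+(\beta_\varphi+\alpha\cos\psi)^2}{r^2}-\frac{\sin^2\psi}{r^2}\alpha^2-|\na\psi|^2\beta^2 .
\]
The form splits into the modes $\alpha=(P+R)\cos m\varphi$, $\beta=(P-R)\sin m\varphi$ and their rotations by $\pi/2m$, for $m\ge1$. Each mode contributes a positive multiple of
\[
q_m=\int\Big(|\na P|^2+|\na R|^2+V_+P^2+V_-R^2+\frac Y{r^2}PR\Big)G_1,\qquad V_\pm=\frac{(m\pm\cos\psi)^2}{r^2}-\frac{|\na N|^2}2 .
\]
Clearly $q_m\ge q_1$. The positive pair $P_0=1-\cos\psi$, $R_0=1+\cos\psi$ comes from the Jacobi field $e_2\times N$, and it solves the Euler--Lagrange system of $q_1$. Integration by parts gives
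\[
q_1=\int\Big(P_0^2\Big|\na\frac P{P_0}\Big|^2+R_0^2\Big|\na\frac R{R_0}\Big|^2-\frac{Y\sin^2\psi}{2r^2}\Big(\frac P{P_0}-\frac R{R_0}\Big)^2\Big)G_1 .
\]
This is nonnegative by Lemma \ref{lem:modica}.

\medskip\noindent
\emph{Part 4.} For star-shaped data, the two defects lie on opposite sides of the origin. The axis value is $\pi$ between them and $0$ outside. So at time $T$ the axis value is $0$ except at $x_*$, where the band is $(0,\pi)$.

For $\kappa>1$ put $\psi_\kappa(x,t)=\psi(\kappa x,\kappa^2t)$. Theorem \ref{thm:main}(1) and the strong maximum principle give $0\le\psi_\kappa<\psi$ for $r>0$ and $t>0$. Suppose that $\psi_\kappa$ has a singular point $X$ at time $T$. By (S), it has axis values at least $\pi$ arbitrarily close to $X$. This forces $X=(x_*,T)$, and both flows have the band $(0,\pi)$ there. That contradicts Proposition \ref{prop:strong}. So $n$ is regular at time $\kappa^2T$ for every $\kappa>1$. \qed

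\subsection{Examples of admissible data}\label{sec:ex}

Let $\theta_\pm$ be the polar angles seen from $\pm e_3$, and let $\bar\psi=\min(\theta_+,\pi-\theta_-)$. This angle is nonincreasing along rays from the origin. Its energy density is
\[
\max\big(2|x-e_3|^{-2},\ 2|x+e_3|^{-2}\big),
\]
which is strictly less than the sum of two hedgehog densities. So each Gaussian average in the definition of the entropy is less than $2$. As $(x,\tau)$ leaves every compact subset of $\R^3\times(0,\infty)$, the upper limit of these averages is at most $1$. Hence the entropy is less than $2$.

Now put $\psi_0=\chi(|x|)\bar\psi$, where $\chi$ is a nonincreasing cutoff with $\chi=1$ on $[0,R]$ and $\rho|\chi'(\rho)|\le1/R$. Outside $B_R$ we have $\bar\psi\le\pi/2+O(1/R)$. So the cutoff multiplies the energy density by at most $1+O(1/R)$. For large $R$ we obtain a star-shaped admissible map with two defects. Finitely many copies of it, placed far apart on the axis, give admissible maps with any even number of defects.

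Finally, let $n_0$ be any admissible map. Near each defect, $\pa_z\psi_0$ has a fixed sign. Choose a smooth axially symmetric vector field $\xi e_3$, supported in these neighbourhoods, with $\xi\ne0$ on $D$ and $\xi\,\pa_z\psi_0\ge0$. Let $n_0^\sigma$ be the composition of $n_0$ with the flow of this field at time $\sigma$. That flow is bi-Lipschitz with constant $1+O(|\sigma|)$, so $\lambda(n_0^\sigma)<2$ for small $|\sigma|$. This family passes through $n_0$, is continuous in $H^1$, and satisfies the hypothesis of Theorem \ref{thm:main}(2).

\end{document}
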